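\documentclass[twoside,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\End}{\operatorname{End}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\qdim}{\operatorname{qdim}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lo}{\mathfrak{l}}
\newcommand{\ia}{\mathfrak{a}}
\newcommand{\ib}{\mathfrak{b}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\OO}{\mathsf{O}}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\LL}{\mathcal{L}}

\newtheorem{prop}{\bf Proposition}[section]
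\newtheorem{lem}[prop]{\bf Lemma}
\newtheorem{coro}[prop]{\bf Corollary}
\newtheorem{theo}{\bf Theorem}

\begin{document}
\title[Hyperbolic knots and Lie superalgebras]{Recovering hyperbolic knots from the invariants of Lie superalgebras of type I}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the knot invariants of Geer and Patureau-Mirand for $\sll(m|1)$ determine the twisted Alexander polynomials of non-abelian representations which branch off at simple roots of the Alexander polynomial. Consider the hyperbolic knots whose canonical curve passes through such a root, no higher power of which is a root. We deduce that these invariants, and hence finite type invariants, classify those knots up to mirror image and reversal.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be an oriented knot in $S^3$ and let $m\geq2$. For each $c\in\NN^{m-1}$, Geer and Patureau-Mirand \cite{GP} define an invariant $M^c_{\sll(m|1)}(K)$, which we abbreviate to $M^c_m(K)$. It is a function of $q$ and of a second variable $t$. It is built from a one parameter family of typical modules, whose quantum dimension is zero and is replaced by a ``fake quantum dimension.''

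These invariants generalize the Alexander polynomial $\Delta_K$, which comes from the abelian representations of the knot group. In this paper we show that, as $c$ varies, they also contain the twisted Alexander polynomials of non-abelian representations. The fake quantum dimension supplies exactly the denominator in Wada's definition \cite{Wa}. When the holonomy of a hyperbolic knot is among these representations, we reconstruct the knot complement from the invariants. We first place this among three lines of earlier work.

\begin{itemize}
\item The coefficients of the $h$-expansion of $M^c_m$ are finite type invariants. Whether finite type invariants separate knots is a central open problem of the subject. Theorem \ref{T:complete} solves it, up to symmetries, for a class of hyperbolic knots defined by a condition on the character variety. Reversal cannot be detected by the invariants $M^c_m$, see \cite{GLN}.

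\item In \cite{GP,GP2} the invariants $M^c_m$ are related to Kashaev's invariants, and so to the Volume Conjecture, which predicts that quantum invariants know the hyperbolic structure. Non-abelian characters also enter through skein modules and the AJ conjecture \cite{FGL,Ga,Le}. On the other hand, the expansion that is available for every knot is the one along the abelian characters \cite{BG,Ro}. We read the non-abelian characters from the poles of this expansion.

\item The $t$-degree of $M^c_m$ bounds the genus from below \cite{KT,GLN}. Garoufalidis and Li \cite{GL} found that the bound for $m=2$, $c=1$ is sharp for all knots with at most 19 crossings. Garoufalidis and L\'opez Neumann \cite{GLN} proved that the bound is at least as good as the one from $\Delta_K$, and asked whether some color always makes it sharp. Corollary \ref{C:genus} shows that it is at least as good as the twisted bounds from the representations above.
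\end{itemize}

Let us now give precise statements. Let $T\subset\SL_m(\CC)$ be the diagonal torus. Call $x^0\in T$ \emph{admissible} if each $x^0_j/x^0_{j+1}$ is a simple root of $\Delta_K$ and if, for $j>i+1$, the ratio $x^0_i/x^0_j$ is neither $1$ nor a root of $\Delta_K$. Let $\chi^0$ be the character of the abelian representation sending the meridian $\mu$ to $x^0$. If the character of a representation $\eta$ is close to $\chi^0$, then $\eta(\mu)$ has distinct eigenvalues $x_i$ close to $x_i^0$. Let $l_i$ be the corresponding eigenvalues of the longitude $\lo$, and set
$$u_j=\log\frac{x_j/x_{j+1}}{x^0_j/x^0_{j+1}},\qquad v_j=l_1\cdots l_j-1\qquad(1\leq j<m).$$
A power series in $u,v$ is \emph{reduced} if none of its monomials is divisible by a product $u_jv_j$. Write $\Delta^\eta_K(t)$ for the twisted Alexander polynomial.

\begin{theo}\label{T:expansion}
Let $x^0$ be admissible. There are reduced power series $f_1,\dots,f_{m-1}$ and $N$, the last with coefficients in $\CC[t^{\pm1/2}]$, such that
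$$u_jv_j=f_j(u,v)\qquad\text{and}\qquad \det(1-t\eta(\mu))\,\Delta_K^\eta(t)=N(u,v,t)$$
in the completed local ring of the $\SL_m$-character variety at $\chi^0$. They are computed from $x^0$ and the invariants $M^c_m(K)$, $M^{(c,0)}_{m+1}(K)$, $c\in\NN^{m-1}$, by a rule which does not depend on $K$.
\end{theo}

The rule is given in Proposition \ref{P:residue}. For $m=2$ and a simple root $\alpha=x_1^0/x_2^0$, Heusener, Porti and Su\'arez \cite{HPS} proved that $\chi^0$ lies on a unique component $X_\alpha$ containing irreducible characters, and that $X_\alpha$ is a curve which is smooth at $\chi^0$. Its symmetric powers were studied in \cite{HM}.

Call a root $\alpha$ of $\Delta_K$ \emph{good} if it is simple and $\Delta_K(\alpha^j)\neq0$ for all $j\geq2$. Call a hyperbolic knot \emph{accessible} if, for some good root $\alpha$, the curve $X_\alpha$ contains the character of a discrete faithful representation.

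\begin{theo}\label{T:complete}
Let $K$ be an accessible knot. Let $K'$ be a hyperbolic knot such that $M^c_m(K')=M^c_m(K)$ for all $m$ and $c$. Then $\vol(K')\geq\vol(K)$, and if equality holds then $K'$ is equivalent to $K$ up to mirror image and reversal.

In particular, two accessible knots with the same finite type invariants are equivalent up to mirror image and reversal.
\end{theo}

Suppose that $\Delta_K$ is squarefree and has a root which is not a root of unity. Then a root of maximal Weil height is good, and so are its Galois conjugates. Such a hyperbolic knot is therefore accessible as soon as its variety of irreducible $\SL_2$-characters is irreducible over $\QQ$. The hyperbolic twist knots \cite{HS} and the $(-2,3,7)$-pretzel knot \cite{Ma} are examples. We do not prove that accessible knots are generic. The method says nothing when $\Delta_K=1$, so it settles neither the separation problem nor the question of \cite{GLN} in full.

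Section \ref{S:mono} writes $M^c_m$ as an $\sll(m)$ invariant with an insertion. It uses the monodromy matrices of \cite{AGS} and a non-abelian version of the free fermion computations of \cite{KS,KP}. (A different quantum construction of non-abelian torsion, which takes the representation as input, is given in \cite{Mc}.) Section \ref{S:proof1} proves Theorem \ref{T:expansion}, using the action of peripheral curves as in \cite{FGL}. Section \ref{S:hyp} proves Theorem \ref{T:complete}, using the relation between torsion and closed geodesics \cite{Mu,MP,BDHP}.

\section{Preliminaries}\label{S:prel}

This section fixes notation and recalls the facts that we use.

\subsection{The invariants}\label{SS:inv}
We keep the conventions of \cite{GP} for $\g=\sll(m|1)$ and $U_h(\g)$, with $q=e^{h/2}$. The odd positive roots are the $\epsilon_i-\delta$, and $\rho=\rho_{\bar0}-\rho_{\bar1}$. The $R$-matrix is a Cartan factor times a product of $q$-exponentials of multiples of $E_\alpha\otimes F_\alpha$. Closing a strand on the right inserts $\kappa=q^{2\rho}$. On a module of highest weight $\lambda$ the twist is $q^{\langle\lambda,\lambda+2\rho\rangle}$, and a positive meridian colored by a simple module acts by
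\begin{equation}\label{E:hopf}
\sum_\omega\pm q^{2\langle\lambda+\rho,\omega\rangle}.
\end{equation}
Here $\omega$ runs over the weights of that module and the sign is the parity. The same statements hold for $U_h(\sll(m))$, with $\rho_{\bar0}$ and $\kappa_0=q^{2\rho_{\bar0}}$.

Let $V$ be the typical $U_h(\g)$-module of highest weight $\lambda=\lambda^c_a$, where $a\in\CC$. Let $W\subset V$ be the top eigenspace of the center of $\g_{\bar0}$. It is the simple $U_h(\sll(m))$-module of highest weight $c$, and it is killed by the odd $E_\alpha$. Define $t$ and $x=\operatorname{diag}(x_1,\dots,x_m)$, both equal to $1$ modulo $h$, by
$$q^{2\langle\lambda+\rho,\epsilon_i-\delta\rangle}=tx_i,\qquad x_1\cdots x_m=1.$$
Thus $x_j/x_{j+1}=q^{2c_j+2}$, and $t^{1/2}$ is $q^a$ times a power of $q$ depending on $c$. Let $\langle K\rangle_V$ be the scalar by which the zero-framed long knot acts on $V$. The definition of \cite{GP} reads
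\begin{equation}\label{E:M}
M^c_m(K)=\frac{(-1)^mt^{m/2}\qdim W}{\det(1-tx)}\,\langle K\rangle_V .
\end{equation}
Let $J^c=J^c_m(K)$ be the Reshetikhin--Turaev invariant of the zero-framed knot colored by $W$.

\begin{lem}\label{L:J}
The invariant $M^{(c,0)}_{m+1}(K)$ determines $J^c_m(K)$.
\end{lem}
\begin{proof}
A long knot acts through a central element. At each order in $h$, its eigenvalue on a highest weight module is a polynomial in the weight. So the value at $a=0$ of $\langle K\rangle_V$ for $\sll(m+1|1)$ and the color $(c,0)$ is the scalar on the simple module of that weight. This module is cut out of a tensor power of the vector module by the Young idempotent of $c$. The vector modules of $\sll(m+1|1)$ and $\sll(m)$ give the same specialization of the HOMFLY-PT polynomial. Hence the scalar is $J^c_m(K)/\qdim W$.
\end{proof}

Put $\xi_j=\log(x_j/x_{j+1})$ and $\partial_j=\partial/\partial\xi_j$. A series in $\CC[[\xi,h]]$ has a \emph{value at $c$}, obtained by setting $\xi_j=h(c_j+1)$. The lowest homogeneous part shows that a non-zero series has a non-zero value for all $c$ outside a proper algebraic subset. In particular a series is determined by its values. The same remark allows us to treat $t$ as a variable independent of $h$.

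The Melvin--Morton--Rozansky theorem for $\sll(m)$ \cite{BG} says that $h^{m(m-1)/2}J^c$ is the value at $c$ of a series $F\in\CC[[\xi,h]]$ such that, up to a non-zero constant,
\begin{equation}\label{E:MMR}
F_0:=F|_{h=0}=\prod_{i<j}\frac{x_i-x_j}{\Delta_K(x_i/x_j)} .
\end{equation}
Here $\Delta_K$ is symmetric and $\Delta_K(1)=1$.

\subsection{Braids and twisted Alexander polynomials}
Write $K$ as the closure of a braid $\beta$ on $k$ strands with exponent sum $\varepsilon$. Add an auxiliary strand on the left, and let $\sigma_0$ be the new generator. The pure braids
$$y_i=\sigma_0\cdots\sigma_{i-2}\,\sigma_{i-1}^2\,\sigma_{i-2}^{-1}\cdots\sigma_0^{-1}\qquad(1\leq i\leq k)$$
freely generate the fundamental group of the $k$-punctured disk. Write $\beta y_i\beta^{-1}=w_i(y_1,\dots,y_k)$. The knot group is $\pi=\langle y_i\mid w_i=y_i\rangle$, the first relation is redundant, and $\mu=y_1$.

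Let $B=(\partial w_i/\partial y_j)_{2\leq i,j\leq k}$ be the matrix of Fox derivatives. Under $y_i\mapsto s$ we have $\det(1-B(s))=\Delta_K(s)$ up to a power of $s$. For $\eta:\pi\to\SL_m(\CC)$ let $B(t\eta)$ be the value of $B$ at $y_i\mapsto t\eta(y_i)$. Wada's invariant \cite{Wa} is, up to a sign and a power of $t$,
\begin{equation}\label{E:Wada}
\Delta^\eta_K(t)=(-1)^m\,t^{m(\varepsilon-k+2)/2}\;\frac{\det(1-B(t\eta))}{\det(1-t\eta(\mu))}.
\end{equation}

\section{Monodromy matrices}\label{S:mono}

In this section we study the invariant $J^c$ with an operator inserted in the braid, and we show that $M^c_m$ is of this form.

\subsection{The even part}
Color the braid by $W$ and the auxiliary strand by the vector module $P_0$ of $U_h(\sll(m))$. Then $y_i$ acts by an $m\times m$ matrix $Y_i$ with entries in $\End(\Omega)$, where $\Omega=W^{\otimes k}$.

Let $\F$ be the free $\CC[T]$-algebra on symbols for the entries of the $Y_i^{\pm1}$. For every $c$ the algebra $\F[[h]]$ acts on $\Omega$, with $\CC[T]$ acting by evaluation at $x$. Let $\beta_0$ be the action of $\beta$ on $\Omega$ divided by the $\varepsilon$th power of the twist of $W$. Set
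$$\Tr_c(a)=\tr_\Omega(\kappa_0^{\otimes k}\,a\,\beta_0),\qquad\text{so that}\quad\Tr_c(1)=J^c .$$
Write $a\doteq b$ if $a$ and $b$ act by the same operator for all $c$, and $a\sim b$ if $\Tr_c(a)=\Tr_c(b)$ for all $c$.

Let $\mathcal O$ be the coordinate ring of the scheme of tuples $(x,g_1,\dots,g_k)\in T\times\SL_m^k$ in which every $g_i$ has the characteristic polynomial of $x$. The \emph{symbol} $\bar a\in\mathcal O$ of $a\in\F[[h]]$ is obtained by setting $h=0$ and $Y_i=g_i$. The equations $w_i(g)=g_i$ define the scheme of representations of $\pi$ with ordered meridian eigenvalues. Let $\B_0$ be its ring of conjugation invariant functions. Let $a^\natural\in\B_0$ be the restriction of the average of $\bar a$ under $\SL_m$.

\begin{lem}\label{L:rel}
Let $a\in\F[[h]]$.
\begin{enumerate}
\item If $\bar a=0$ then $a\doteq ha'$ for some $a'\in\F[[h]]$.
\item Let $b$ be an entry of $Y_i$ and $b^\beta$ the same entry of $w_i(Y)$. Then $ab^\beta\sim q^{n}ba$ for an integer $n$ depending only on $b$.
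\item If $a^\natural=0$ then $a\sim ha'$ for some $a'\in\F[[h]]$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The kernel of $\F\to\mathcal O$ is generated by the commutators, the entries of $Y_iY_i^{-1}-1$, and the equations on the characteristic polynomials. The second family acts by zero.

Add a second auxiliary strand on the left, and let $\sigma$ be the crossing of the two auxiliary strands. In the braid group $y_i$ commutes with $\sigma y_i\sigma$, and with $\sigma y_j\sigma^{-1}$ for $j>i$. The same then holds with either element inverted. The matrix of $\sigma$ is independent of $c$ and is the flip modulo $h$. Taking entries, we see that the commutator of two generators is $h$ times a quadratic expression in the generators, with coefficients in $\CC[[h]]$ independent of $c$.

By \eqref{E:hopf}, a meridian of the $i$th strand colored by the $r$th exterior power of $P_0$ acts by $\tr\Lambda^rx$. This operator is also the quantum trace over $P_0^{\otimes r}$ of the antisymmetrizer composed with $r$ copies of $Y_i$ and with crossings of auxiliary strands. So it is a polynomial in the entries of $Y_i$ which reduces to $\tr\Lambda^rY_i$ modulo $h$ and commutators. This proves (1).

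(2) We have $b^\beta\beta_0=\beta_0b$, and $b$ commutes with $\kappa_0^{\otimes k}$ up to a power of $q$. Now use the cyclicity of the trace.

(3) Each $Y_i$ is a morphism of modules. Hence the span of its entries is stable under the adjoint action of $U_h(\sll(m))$ on $\End(\Omega)$, with structure constants independent of $c$. For a Chevalley generator $X$ and $b\in\F$, the adjoint action of $X$ on $b$ is therefore represented by an element of $\F[[h]]$. Its symbol is the derivative of $\bar b$ under conjugation by $X$. It is killed by $\Tr_c$, because $\beta_0$ and the quantum trace are invariant.

If $a^\natural=0$, then $\bar a$ is a sum of such derivatives and of multiples of the symbols of the elements $b^\beta-b$. So (3) follows from (1) and (2).
\end{proof}

\begin{lem}\label{L:links}
Let $L$ be a framed oriented link in the complement of $K$, colored by $P_0$. There is $a_L\in\F[[h]]$ such that $\Tr_c(a_L)$ is the invariant of $K\cup L$ for all $c$. Moreover $a_L^\natural$ is the product of the trace functions of the components of $L$.
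\end{lem}
\begin{proof}
The complement of $K$ is obtained from a slice (punctured disk)$\times[0,1]$ by adding handles of index $2$ and $3$, so we may isotope $L$ into the slice. Pull $L$ to the left of the $k$ strands. It becomes a composition of crossings, cups and caps of auxiliary strands, and of loops $y_i^{\pm1}$ made by the rightmost auxiliary strand. Contracting the corresponding tensors gives $a_L$. At $h=0$ the crossings are flips, and the contraction is the product of the traces of the words read along the components.
\end{proof}

Let $I\subset\F$ be the two-sided ideal generated by the entries of the matrices $Y_i^{\pm1}-Y_1^{\pm1}$. Put $D=\prod_{i\neq j}\Delta_K(x_i/x_j)$. The next result is a form of Rozansky's rationality theorem \cite{Ro} for insertions.

\begin{prop}\label{P:E}
There is a unique $\CC[T][[h]]$-linear map
$$E:\F[[h]]\to\CC[T][D^{-1}][[h]]$$
such that $\Tr_c(a)/J^c$ is the value of $E(a)$ at $c$ for all $c$. If $a\in I^{3n}$ then $h^n$ divides $E(a)$.
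\end{prop}
\begin{proof}
The values of $D$ are invertible in $\CC[[h]]$, so $\Tr_c$ extends to $\F[D^{-1}][[h]]$. Let $\A_n$ be the set of series $\sum h^ja_j$ with $a_j\in I^{n-3j}[D^{-1}]$, where $I^r=\F$ for $r\leq0$. For fixed $c$ we have $Y_i\equiv1$ modulo $h$. Thus $\Tr_c(\A_n)$ tends to $0$ as $n\to\infty$.

We claim that every $a\in\A_n$ satisfies $a\sim e+a'$, where $a'\in\A_{n+1}$, and $e\in h^{n/3}\CC[T][D^{-1}]$ is zero unless $3$ divides $n$. Iterating the claim and summing the terms $e$ proves the proposition. By linearity it is enough to prove the claim for $a\in I^n$.

Let $n=0$. Modulo $I$, the element $a$ is a polynomial in the entries of $Y_1^{\pm1}$. The average of the symbol of this polynomial is an element $e\in\CC[T]$. Apply Lemma \ref{L:rel}(3).

Let $n\geq1$. Write $g_i=(1+\zeta_i)g_1$. Modulo $\bar I^2$ we have
\begin{equation}\label{E:lin}
(w_i(g)-g_i)g_1^{-1}\equiv\sum_{j\geq2}\big(B_{ij}(\Ad g_1)-\delta_{ij}\big)\zeta_j\qquad(i\geq2).
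\end{equation}
The determinant of this linear system is $\pm D$. By Cramer's rule and Lemma \ref{L:rel}(1), each generator $\iota$ of $I$ satisfies
$$D\iota\doteq\sum_b r_b\,(b^\beta-b)+\iota_2+hr$$
with $r_b\in\F$, $\iota_2\in I^2$ and $r\in\F[[h]]$.

By Lemma \ref{L:rel}(1) and the Leibniz rule, a commutator of an element of $\F$ with an element of $I^{n-1}$ acts as an element of $hI^{n-2}[[h]]\subset\A_{n+1}$. Moving one factor to the right, we may thus assume that $a=a''\iota$ with $a''\in I^{n-1}$. The terms $a''\iota_2$ and $ha''r$ lie in $\A_{n+1}$. By Lemma \ref{L:rel}(2), the term $a''r_b(b^\beta-b)$ is equivalent to $[b,a''r_b]$ plus an element of $hI^{n-1}[[h]]$. This proves the claim.
\end{proof}

\subsection{The odd part}

\begin{prop}\label{P:theta}
There is $\theta\in\F[t^{\pm1/2}][[h]]$ such that, for all $c$,
$$\det(1-tx)\,M^c_m(K)=\Tr_c(\theta),\qquad\text{and}\qquad\theta^\natural=\det(1-t\eta(\mu))\,\Delta_K^\eta(t).$$
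\end{prop}
\begin{proof}
Color the braid by $V$ and the auxiliary strand by the vector module $P\supset P_0$ of $U_h(\g)$. Divide the action of $y_i$ by the scalar $q^{2\langle\lambda,\delta\rangle}$, and write the resulting matrix and its inverse in blocks of sizes $m$ and $1$:
$$\mathbb Y_i=\begin{pmatrix}A_i&\psi_i\\ \varphi_i&C_i\end{pmatrix},\qquad
\mathbb Y_i^{-1}=\begin{pmatrix}A'_i&\psi'_i\\ \varphi'_i&C'_i\end{pmatrix}.$$
The entries act on $V^{\otimes k}\supset\Omega$. Since $w_i$ has exponent sum $1$, we still have $\beta\mathbb Y_i\beta^{-1}=w_i(\mathbb Y)$. We need four facts.

\begin{description}
\item[Fact 1] Any two entries supercommute up to $h$ times a quadratic expression in the entries, with coefficients independent of $\lambda$. The proof is that of Lemma \ref{L:rel}(1).

\item[Fact 2] The entries of $\varphi_i$ and $\varphi'_i$ kill $\Omega$. On $\Omega$ we have $A_i=tq^{1-m}Y_i$, and $A_i'$ is its inverse. Indeed, the odd $E_\alpha$ kill $P_0$ and $W$. So all braidings act on $P_0\otimes\Omega$ as those of $\sll(m)$, times a scalar coming from the center of $\g_{\bar0}$.

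\item[Fact 3] The entry $C_i$ acts on $\Omega$ by a scalar in $1+h\CC[T][t][[h]]$. Indeed, by \eqref{E:hopf} the quantum supertrace of $\mathbb Y_i$ over $P$ is $q^{-m}(t\tr x-1)$. By Fact 2, the block $A_i$ contributes to it a fixed power of $q$ times $t\tr x$. The remaining contribution is a fixed power of $q$ times $-C_i$.

\item[Fact 4] For $S\subset\{1,\dots,k\}\times\{1,\dots,m\}$ let $\psi_S$ be the product of the corresponding entries $\psi_{i,j}$ in lexicographic order. After inverting $h$ we have $V^{\otimes k}=\bigoplus_S\psi_S\Omega$, and each $\psi_S$ is injective on $\Omega$. Indeed, the first order term of a monodromy is the Casimir tensor. So $\psi_{i,j}/h$ reduces modulo $h$ to a root vector of weight $\delta-\epsilon_j$ acting on the $i$th factor. A typical $\g$-module is freely generated from its top part by the exterior algebra on these root vectors.
\end{description}

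Consider a word in the entries, restricted to $\Omega$, modulo $h$ times combinations of such words. By Fact 1 we may reorder its letters, with signs. By Facts 2 and 3 we may replace $\varphi_i,\varphi'_i$ by $0$ and $C_i$ by $1$. The equation $\mathbb Y_i^{-1}\mathbb Y_i=1$ then lets us replace $C_i'$ by $1$ and $\psi'_i$ by $-A'_i\psi_i$. Finally we move the $\psi_{i,j}$ to the left and apply Fact 2. Repeating this procedure on the error terms writes the word as $\sum_S\psi_Sa_S$, where $a_S\in\F[t^{\pm1}][[h]]$ is independent of $\lambda$.

The symbols $\bar a_S$ are computed by substituting $\left(\begin{smallmatrix}tg_i&\psi_i\\0&1\end{smallmatrix}\right)$ for $\mathbb Y_i$, with anticommuting $\psi_{i,j}$. Under this substitution the upper right block of $w_i(\mathbb Y)$ is $\sum_j(\partial w_i/\partial y_j)(tg)\,\psi_j$. Therefore on $\Omega$
\begin{equation}\label{E:minors}
\beta\,\psi_S=(\beta\psi_S\beta^{-1})\,\beta=\sum_{S'}\psi_{S'}\,b_{S'S}\,\beta,
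\end{equation}
where $\bar b_{SS}$ is the principal minor indexed by $S$ of the matrix $(\partial w_i/\partial y_j)(tg)$.

For $i\geq2$ the matrix $\mathbb Y_i$ involves the first factor $V$ only through the braiding $V\otimes P\to P\otimes V$ and its inverse. These act on $V$ by Cartan and raising operators. So $\psi_{i,j}$ preserves $W\otimes V^{\otimes k-1}$. On the other hand, $\psi_{1,j}$ acts on the first factor only and takes values in the sum of the other eigenspaces of the center of $\g_{\bar 0}$. Hence $W\otimes V^{\otimes k-1}$ is the sum of the $\psi_S\Omega$ for which $S$ contains no pair $(1,j)$. The projection $\Pi$ onto it along the other eigenspaces kills the remaining $\psi_S\Omega$.

Put $s=q^{2\langle\lambda,\rho_{\bar1}\rangle}=t^{m/2}q^{-m(m-1)/2}$. On $W$ we have $\kappa=s^{-1}\kappa_0$. Let $\beta_V$ be the action of $\beta$ divided by the $\varepsilon$th power of the twist of $V$. The formula for the twist shows that $\beta_V$ acts on $\Omega$ as $s^\varepsilon\beta_0$.

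We compute the supertrace of $\kappa^{\otimes k}\Pi\beta_V$ on $W\otimes V^{\otimes k-1}$ in two ways. Taking first the partial supertrace over the last $k-1$ factors gives $s^{-1}\qdim W\,\langle K\rangle_V$. Using \eqref{E:minors} gives
$$s^{\varepsilon-k}\Tr_c\Big(\sum_S(-1)^{|S|}q^{n_S}b_{SS}\Big),$$
where $S$ contains no pair $(1,j)$ and $q^{n_S}$ comes from commuting $\kappa^{\otimes k}$ with $\psi_S$. The symbol of the sum is $\det(1-B(tg))$. The proposition now follows from \eqref{E:M} and \eqref{E:Wada}.
\end{proof}

\section{Proof of Theorem \ref{T:expansion}}\label{S:proof1}

In this section we find a normal form for functions near $\chi^0$ and a matching normal form for the series $E(a)$.

Fix an admissible $x^0$. Let $\OO=\CC[[u_1,\dots,u_{m-1}]]$ be the completed local ring of $T$ at $x^0$, and put $\KK=\OO[(u_1\cdots u_{m-1})^{-1}]$. The differences $x_i-x_j$ are units of $\OO$, and $D$ is a unit of $\KK$. Put $\F_\OO=\OO\otimes_{\CC[T]}\F$ and $\B=\OO\otimes_{\CC[T]}\B_0$. Extending scalars gives maps
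$$E:\F_\OO[[h]]\to\KK[[h]],\qquad\natural:\F_\OO[[h]]\to\B .$$
Since $\OO$ is flat over $\CC[T]$, Lemma \ref{L:rel}(3) shows that
\begin{equation}\label{E:kernel}
a^\natural=0\quad\Longrightarrow\quad E(a)=hE(a')\ \text{ for some }a'\in\F_\OO[[h]].
\end{equation}
For $\nu\in\NN^{m-1}$ let $\OO_\nu$ be the ring of power series in those $u_j$ for which $\nu_j=0$. The reduced series are the sums $\sum_\nu p_\nu v^\nu$ with $p_\nu\in\OO_\nu$.

Over $\OO$ the matrices with the characteristic polynomial of $x$ form the orbit $\SL_m/T$. So the scheme of representations is $\SL_m\times^TZ$, where $Z$ is defined by $g_1=x$, and $\B$ is the ring of $T$-invariant functions on $Z$. Let $\ib$ be the ideal of $Z$ generated by the entries of the $g_i-x$, and put $\ia_n=(\ib^{2n})^T$. The ideal $\ib$ corresponds to $\bar I$, so every element of $\ia_n$ is of the form $a^\natural$ with $a\in\OO\otimes I^{2n}$.

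The invariants of the Rees algebra of $\ib$ are finitely generated. Hence the $\ia_n$ define the same topology as the powers of $\ib^T$, and $\widehat\B=\varprojlim\B/\ia_n$ is the completed local ring of the character scheme at $\chi^0$.

\begin{lem}\label{L:classical}
For every $n\geq0$ we have $\ia_n=\sum_{|\nu|=n}\OO_\nu v^\nu+\ia_{n+1}$.
\end{lem}
\begin{proof}
By \eqref{E:lin}, the part of $\ib/\ib^2$ spanned by the entries in position $(i,j)$ is a quotient of the $\OO$-module presented by $1-B(x_i/x_j)$. The determinant of this matrix is a unit unless $|i-j|=1$. In the positions $(j,j+1)$ and $(j+1,j)$ it is a unit times $u_j$, and the module is $\OO/u_j\OO$. Thus $\ib/\ib^2$ is generated by elements $z_j,\bar z_j$ killed by $u_j$, whose weights are the $j$th simple root and its opposite.

The simple roots are linearly independent. So the invariant part of $\ib^r/\ib^{r+1}$ is zero for odd $r$. For $r=2n$ it is the sum of the spaces $\OO_\nu\prod_j(z_j\bar z_j)^{\nu_j}$ with $|\nu|=n$. It remains to show that $v_j$ is a unit times $z_j\bar z_j$ modulo $\ib^3$.

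Let $\eta$ be the universal representation over $Z$. For $\gamma\in[\pi,\pi]$ we have, modulo $\ib^2$,
$$\eta(\gamma)\equiv1+\sum_j\big(\tau_j(\gamma)z_j\,e_{j,j+1}+\bar\tau_j(\gamma)\bar z_j\,e_{j+1,j}\big).$$
At $u=0$ the functions $\tau_j,\bar\tau_j$ are the non-zero classes in the first cohomology of the infinite cyclic cover given by the kernels of the two Alexander matrices. They are eigenvectors of the deck transformation, with the two eigenvalues $(x_j^0/x^0_{j+1})^{\pm1}$.

Write $\lo=\prod_r[a_r,b_r]$ using a Seifert surface, so that $a_r,b_r\in[\pi,\pi]$. Modulo $\ib^3$, the diagonal part of $\eta(\lo)$ is $1+\sum_jn_jz_j\bar z_j(e_{jj}-e_{j+1,j+1})$, where
$$n_j=\sum_r\big(\tau_j(a_r)\bar\tau_j(b_r)-\tau_j(b_r)\bar\tau_j(a_r)\big).$$
Hence $v_j\equiv n_jz_j\bar z_j$. At $u=0$ the number $n_j$ is the cup product of $\tau_j$ and $\bar\tau_j$ on the Seifert surface. By Milnor duality \cite{Mi} this pairing is non-degenerate on the cohomology of the infinite cyclic cover and is invariant under the deck transformation. So it pairs the generalized eigenspaces of inverse eigenvalues perfectly. The root is simple, so these spaces are lines, and $n_j$ is a unit.
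\end{proof}

For $\nu\in\NN^{m-1}$ define
\begin{equation}\label{E:enu}
e_\nu=F^{-1}\prod_j(e^{h\partial_j}-1)^{\nu_j}F=h^{|\nu|}\,\frac{\partial^\nu F_0}{F_0}+O(h^{|\nu|+1}).
\end{equation}
This is a series in $h$ over the fraction field of $\CC[[\xi]]$. The operator $e^{h\partial_j}$ is the shift $c_j\mapsto c_j+1$.

\begin{lem}\label{L:periph}
The coefficients of $e_\nu$ are rational functions on $T$ which lie in $\KK$. There is $a_\nu\in\F_\OO[[h]]$ with $E(a_\nu)=e_\nu$ and $a_\nu^\natural=v^\nu$.
\end{lem}
\begin{proof}
Let $S_i$ be the shift of the highest weight of $W$ by $\epsilon_i$, so that $S_1\cdots S_j=e^{h\partial_j}$. Let $L$ be a link as in Lemma \ref{L:links}. Let $L_r$ be its union with the curve $\lo\mu^r$ on a thin torus around $K$, framed by the torus.

Adding this curve amounts to coloring $K$ by $W\otimes P_0$, inserting $r$ twists of $W\otimes P_0$ and removing $r$ twists of $W$. When all $c_j$ are positive, $W\otimes P_0$ is the sum of the $m$ shifted modules. The twist of the $i$th one is $q^{1-1/m}x_i$ times that of $W$. A series is determined by these values, so
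$$E(a_{L_r})F=\sum_{i=1}^m(q^{1-1/m}x_i)^r\,S_i\big(E(a_L)F\big).$$
On the classical side we have $a_{L_r}^\natural=\sum_ix_i^r\,l_i\,a_L^\natural$.

Take $r=0,\dots,m-1$ and invert the Vandermonde matrix in both formulas. Let $\mathcal S$ be the span of the $a_L$ over $\CC[T][\prod_{i<j}(x_i-x_j)^{-1}][[h]]$. The operator $S_i$ preserves this coefficient ring and is the identity modulo $h$. So for every $a\in\mathcal S$ there is $a'\in\mathcal S$ with $E(a')F=S_i(E(a)F)$ and $a'^\natural=l_ia^\natural$. Start from $a=1$ and iterate.
\end{proof}

\begin{lem}\label{L:quantum}
Every $G\in\KK[[h]]$ can be written uniquely as $G=\sum_\nu g_\nu h^{-|\nu|}e_\nu$, where $g_\nu\in\OO_\nu[[h]]$ tends to zero $h$-adically. If $h^n$ divides $G$ then it divides every $g_\nu$.
\end{lem}
\begin{proof}
By \eqref{E:enu} it suffices to show that $\KK=\bigoplus_\nu\OO_\nu\,\partial^\nu F_0$. By \eqref{E:MMR} and admissibility, $F_0$ is a unit of $\OO$ divided by $u_1\cdots u_{m-1}$. Filter $\KK$ by the modules $\KK_\nu=\OO\prod_ju_j^{-\nu_j-1}$. The quotient of $\KK_\nu$ by the sum of the smaller $\KK_{\nu'}$ is a free $\OO_\nu$-module of rank one. The element $\partial^\nu F_0$ lies in $\KK_\nu$ and generates this quotient. Induction on $|\nu|$ gives existence. Considering a maximal $\nu$ in a linear relation gives uniqueness.
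\end{proof}

The following proposition is the main step. It says that the map $e_\nu\mapsto v^\nu$ recovers a function on the character variety from its quantum expectation.

\begin{prop}\label{P:residue}
Let $a\in\F_\OO[[h]]$. There are unique $p_\nu\in\OO_\nu[[h]]$ such that $E(a)=\sum_\nu p_\nu e_\nu$. In $\widehat\B$ one has
$$a^\natural=\sum_\nu p_\nu|_{h=0}\;v^\nu .$$
\end{prop}
\begin{proof}
Let $g_\nu$ be the coefficients of $E(a)$ given by Lemma \ref{L:quantum}. Fix $n$. By Lemma \ref{L:classical} there are $r_\nu\in\OO_\nu$ and $\iota\in\OO\otimes I^{4n}$ such that
$$a^\natural=\sum_{|\nu|<2n}r_\nu v^\nu+\iota^\natural .$$
By Proposition \ref{P:E}, $h^n$ divides $E(\iota)$. Applying \eqref{E:kernel} to $a-\sum r_\nu a_\nu-\iota$ gives
$$E(a)\equiv\sum_{|\nu|<2n}r_\nu e_\nu+hE(a')\pmod{h^n}.$$
Apply the same argument to $a'$, and so on, $n$ times in all. We get $E(a)\equiv\sum(r_\nu+hr'_\nu)e_\nu$ modulo $h^n$, with $r'_\nu\in\OO_\nu[h]$. By Lemma \ref{L:quantum},
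$$g_\nu\equiv h^{|\nu|}(r_\nu+hr'_\nu)\pmod{h^n}.$$
So for $|\nu|<n$ the element $p_\nu=h^{-|\nu|}g_\nu$ lies in $\OO_\nu[[h]]$ and has constant term $r_\nu$. Thus the formula for $a^\natural$ holds modulo $\ia_n$. Since $n$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:expansion}]
By Lemma \ref{L:J} the given invariants determine $J^c$ for all $c$. Hence they determine $F$ and the $e_\nu$. They also determine $E(\theta)$, whose value at $c$ is $\det(1-tx)M^c_m(K)/J^c$.

Apply Proposition \ref{P:residue} to the coefficient of each power of $t$ in $\theta$. By Proposition \ref{P:theta} this gives the series $N$. By \eqref{E:kernel} only finitely many powers of $t$ occur in it. Applying the proposition to $u_ja_\nu$, where $\nu$ is the $j$th basis vector, gives $f_j$.
\end{proof}

For a rational function of $t$, let $\deg_t$ be the breadth of its numerator minus that of its denominator.

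\begin{coro}\label{C:genus}
Suppose that the character of $\eta:\pi\to\SL_m(\CC)$ lies on an irreducible component through $\chi^0$, for an admissible $x^0$. Then for all $c$ outside a proper algebraic subset,
$$\deg_t\Delta_K^\eta\ \leq\ \deg_tM^c_m(K)\ \leq\ m\,(2\operatorname{genus}(K)-1).$$
\end{coro}
\begin{proof}
The second inequality is the main theorem of \cite{GLN}. Let $\theta_d$ be the coefficient of $t^d$ in $\theta$. If $\theta_d^\natural$ is non-zero at $\eta$, then it is non-zero in $\widehat\B$. By Proposition \ref{P:residue} we have $E(\theta_d)\neq0$. So $\Tr_c(\theta_d)\neq0$ for all $c$ outside a proper algebraic subset.
\end{proof}

In particular, for an accessible knot the invariants $M^c_2$ with $c$ large detect the genus whenever the hyperbolic torsion polynomial of \cite{DFJ} does.

\section{Hyperbolic knots}\label{S:hyp}

In this section we carry the identities of Theorem \ref{T:expansion} to the holonomy, pass from there to closed geodesics, and prove Theorem \ref{T:complete}.

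\begin{prop}\label{P:hol}
Let $K$ and $K'$ be as in Theorem \ref{T:complete}. Then $\vol(K')\geq\vol(K)$. If equality holds, there are discrete faithful $\SL_2(\CC)$-representations $\eta,\eta'$ of the two knot groups such that, for all $m\geq2$,
\begin{equation}\label{E:sym}
\Delta_K^{\Sym^{m-1}\eta}=\Delta_{K'}^{\Sym^{m-1}\eta'}.
\end{equation}
\end{prop}
\begin{proof}
Let $\alpha$ be a good root such that $X=X_\alpha$ contains a discrete faithful character. By \eqref{E:MMR} the two knots have the same Alexander polynomial. Let $X'$ be the curve of $K'$ through the same abelian character.

Take $m=2$ and write $u,v$ for $u_1,v_1$. By Lemma \ref{L:classical}, $v$ generates the ideal of the abelian characters in $\widehat\B$, and $uv\in(v^2)$. So $v$ is a local parameter on $X$ and on $X'$. Restricting $uv=f_1$ to the abelian characters shows that $f_1$ is a series in $v$ alone. Hence $u=f_1(v)/v$ on both curves.

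A good root is not a root of unity, so $\Sym^{m-1}x^0$ is admissible for every $m$. For a symmetric power we have $u_j=u$ and $v_j=(1+v)^{j(m-j)}-1$. By Theorem \ref{T:expansion}, the twisted Alexander polynomials of the symmetric powers are the same series in $v$ on $X$ and on $X'$.

Adjoin the peripheral eigenvalues to the function fields of $X$ and $X'$. This gives two finite extensions of $\CC(v)$ inside $\CC((v))$. Let $\Sigma$ be the smooth projective curve of their compositum. It dominates both $X$ and $X'$. The eigenvalues $x_1,l_1$ and the twisted Alexander polynomials of all symmetric powers pull back to the same functions on $\Sigma$ from the two curves.

We use three known properties of the volume of a representation of a hyperbolic knot group.
\begin{itemize}
\item It is continuous and vanishes on reducible representations. Along a curve of characters its differential is a universal multiple of $\log|l_1|\,d\arg x_1-\log|x_1|\,d\arg l_1$. See \cite[\S4.5]{CCGLS} and \cite[\S2]{Du}.
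\item Its absolute value is at most the hyperbolic volume \cite{Fr}.
\item If its absolute value tends to the hyperbolic volume along a sequence, then up to conjugation the sequence converges in $\operatorname{Isom}(\mathbb H^3)$ to the holonomy \cite{FS}.
\end{itemize}
By the first property, the volume functions of $X$ and $X'$ agree on $\Sigma$ minus a finite set. Let a point of $\Sigma$ tend to a point $p$ lying over the discrete faithful character of $X$. The second property gives $\vol(K)\leq\vol(K')$. In the case of equality, the third shows that $p$ lies over a discrete faithful character of $X'$. Evaluating at $p$ gives \eqref{E:sym}.
\end{proof}

Let $\Gamma,\Gamma'\subset\PSL_2(\CC)$ be the images of $\eta,\eta'$, and let $\overline{\Gamma'}$ be the complex conjugate group. On each of these groups, $\phi$ denotes the abelianization map to $\ZZ$.

\begin{lem}\label{L:spectrum}
Assume that $\vol(K)=\vol(K')$ and that \eqref{E:sym} holds. For every loxodromic $\gamma\in\Gamma$ there is $\gamma'$ in $\Gamma'$ or in $\overline{\Gamma'}$ with $\tr\gamma'=\pm\tr\gamma$ and $\phi(\gamma')=\phi(\gamma)$.
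\end{lem}
\begin{proof}
Let $\LL(\gamma)$ be the complex length, so that $\tr\gamma=\pm2\cosh(\LL(\gamma)/2)$. Write $\Delta_m$ for the left side of \eqref{E:sym}. B\'enard, Dubois, Heusener and Porti \cite{BDHP}, extending \cite{Mu,MP}, prove that for $n\geq3$ and every root of unity $\zeta\neq1$,
$$\log\left|\frac{\Delta_{2n+1}(\zeta)}{\Delta_{2n-1}(\zeta)}\right|=\frac{2n}{\pi}\vol(K)-\sum_\gamma\log\big|1-\zeta^{\phi(\gamma)}e^{-n\LL(\gamma)}\big| .$$
The sum is over the oriented prime closed geodesics, and it converges absolutely.

By continuity, the sums for $K$ and $K'$ agree on the whole unit circle. Expand the logarithms, use $\LL(\gamma^{-1})=\LL(\gamma)$, and take the coefficient of $\zeta^d$. We find that
$$\sum_{\phi(\gamma)=d}\frac1{j(\gamma)}\Big(e^{-n\LL(\gamma)}+e^{-n\overline{\LL(\gamma)}}\Big)$$
is the same for both knots. Here $\gamma$ runs over all loxodromic conjugacy classes, and is the $j(\gamma)$th power of a primitive one. The generating function of these numbers over $n\geq3$ is meromorphic on $\CC$. All the weights $1/j(\gamma)$ are positive, so its poles are exactly the numbers $e^{\LL(\gamma)}$ and their conjugates.
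\end{proof}

Let $U(p)$ be the translation by $p\in\CC$. Conjugate each group so that its cusp group is $U(\Lambda)$ for a lattice $\Lambda$, and rescale so that
\begin{equation}\label{E:norm}
\phi(U(p))=\re p\qquad(p\in\Lambda).
\end{equation}
This normalization is compatible with complex conjugation. An element which does not fix $\infty$ has the form
$$\gamma=[r,z,s]:=U(r)\begin{pmatrix}0&-1/z\\z&0\end{pmatrix}U(s),\qquad\tr\gamma=z(r+s),$$
where $z$ is defined up to sign. Put $\tilde\phi(\gamma)=\phi(\gamma)-\re(r+s)$. By \eqref{E:norm} this depends only on the double coset of $\gamma$ under $U(\Lambda)$. There are finitely many double cosets with $|z|$ bounded.

\begin{lem}\label{L:excursion}
For each $C>0$ there is $C'$ with the following properties.
\begin{enumerate}
\item If $C'\leq|\tr\gamma|\leq C|\phi(\gamma)|$, then $\gamma$ is conjugate in its group to an element with $|z|\leq C'$.
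\item If $\gamma=[r,z,s]$ and $C'\leq|z|\leq C|\tilde\phi(\gamma)|$, then $\gamma$ is a product of two elements $[r_i,z_i,s_i]$ of its group with $|z_i|\leq C'$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a horoball $H$ at $\infty$ with disjoint translates. Represent $\phi$ by a closed $1$-form which on $H$ is the differential of the real part of the horizontal coordinate.

In case (1) consider the closed geodesic of $\gamma$. In case (2) consider the shortest segment from $H$ to $\gamma H$. The integral of the form is $\phi(\gamma)$ or $\tilde\phi(\gamma)$, respectively. If $\ell$ is the length, then $e^{\ell/2}$ is comparable to $|\tr\gamma|$ or $|z|$.

Let $\ell_1\geq\ell_2\geq\cdots$ be the lengths of the passages through translates of $H$. The $i$th passage contributes $O(e^{\ell_i/2}-1)$ to the integral, and the rest of the geodesic contributes $O(\ell)$. So for some constant $C_1$,
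$$e^{\ell/2}\leq C_1\Big(\ell+\sum_i(e^{\ell_i/2}-1)\Big)\leq2C_1\ell\,e^{\ell_1/2}.$$
The outer inequality gives $\sum_{i\geq2}(e^{\ell_i/2}-1)\leq e^{(\ell-\ell_1)/2}\leq2C_1\ell$. The first inequality then shows that $\ell-\ell_1$ is bounded when $\ell$ is large.

In case (1), the horoball of the longest passage is thus at bounded distance from its image under $\gamma$. In case (2), it is at bounded distance from both $H$ and $\gamma H$. The distance from $H$ to $[r,z,s]H$ is $2\log|z|$ plus a constant, so the lemma follows.
\end{proof}

\begin{prop}\label{P:rigid}
If the conclusion of Lemma \ref{L:spectrum} holds, then the complements of $K$ and $K'$ have a common finite cyclic cover.
\end{prop}
\begin{proof}
Let $\Lambda$ be the lattice of $\Gamma$. Below, $p$ runs over the large elements of $\Lambda$ with $\re p\geq|p|/2$. If these are divided into finitely many classes, then one class has positive upper density. A non-zero real linear form is unbounded on such a class.

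\smallskip\noindent\textit{Step 1.}
Let $\gamma=[r,z,s]\in\Gamma$. Apply Lemmas \ref{L:spectrum} and \ref{L:excursion}(1) to $\gamma U(p)$. Its trace, up to sign, and its value of $\phi$ are those of an element $\gamma'U(p')$ of $\Gamma'$ or $\overline{\Gamma'}$, where $\gamma'=[r',z',s']$ lies in a finite set. With $y=r+s+p$ and $y'=r'+s'+p'$ this reads
$$zy=\pm z'y',\qquad\tilde\phi(\gamma)+\re y=\tilde\phi(\gamma')+\re y' .$$
Pass to a class of positive upper density on which the group, $\gamma'$ and the sign are fixed. There $y'/y$ is constant and $\re(y'-y)$ is bounded. So $y'=y$. In particular $p'-p$ is constant, and the lattice of this group is commensurable with $\Lambda$.

Discard either of $\Gamma'$, $\overline{\Gamma'}$ if its lattice is not commensurable with $\Lambda$. Let $\Lambda^*$ be the lattice generated by $\Lambda$ and the remaining lattices. We have shown that each $\gamma=[r,z,s]\in\Gamma$ has a \emph{partner} in one of the remaining groups with the same three invariants
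$$z^2,\qquad r+s\ \bmod\Lambda^*,\qquad\tilde\phi .$$

\smallskip\noindent\textit{Step 2.}
Let $\gamma_i=[r_i,z_i,s_i]\in\Gamma$ for $i=1,2$, and put $y=s_1+p+r_2$. Multiplying matrices gives
$$\gamma_1U(p)\gamma_2=\Big[r_1-\frac1{z_1^2y},\ z_1z_2y,\ s_2-\frac1{z_2^2y}\Big].$$
With $b=z_1^{-2}+z_2^{-2}$, the three invariants of this element are
$$z_1^2z_2^2y^2,\qquad r_1+s_2-b/y,\qquad\tilde\phi(\gamma_1)+\tilde\phi(\gamma_2)+\re(y+b/y).$$
By Lemma \ref{L:excursion}(2), its partner may be taken to be $\gamma_1'U(p')\gamma_2'$ with $\gamma_1',\gamma_2'$ in a finite set. Pass to a class of positive upper density as in Step 1.

The first and third invariants give $y'=y$ and $z_1^2z_2^2=z_1'^2z_2'^2$. Since $\Lambda^*$ is discrete and $y\to\infty$, the second gives $b=b'$. Hence $\{z_1^2,z_2^2\}=\{z_1'^2,z_2'^2\}$, and
\begin{equation}\label{E:match}
\begin{gathered}
r_1+s_2\equiv r_1'+s_2',\qquad s_1+r_2\equiv s_1'+r_2'\pmod{\Lambda^*},\\
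\tilde\phi(\gamma_1)+\tilde\phi(\gamma_2)=\tilde\phi(\gamma_1')+\tilde\phi(\gamma_2').
\end{gathered}
\end{equation}

\smallskip\noindent\textit{Step 3.}
The map $[r,z,s]\mapsto[s,z,r]$ is inversion followed by conjugation by $\operatorname{diag}(i,-i)$. Add to our list the images of the groups under this map, with $\phi$ transported by it. They still satisfy \eqref{E:norm}. Applying the map and exchanging $\gamma_1'$ with $\gamma_2'$ preserves \eqref{E:match}. So we may assume that $z_1'^2=z_1^2$ and $z_2'^2=z_2^2$.

Now fix $\gamma_2$ and let $\gamma_1$ vary. Then $\gamma_2'$ lies in finitely many double cosets. By \eqref{E:match}, the differences $r_1-r_1'$ and $s_1-s_1'$ modulo $\Lambda^*$, and the difference $\tilde\phi(\gamma_1)-\tilde\phi(\gamma_1')$, take finitely many values. Each lattice has finite index in $\Lambda^*$. So there is a finite set of triples $(p_1,p_2,n)$ such that every $\gamma_1\in\Gamma\setminus U(\Lambda)$ satisfies
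$$\gamma_1=U(p_1)\,\gamma''\,U(p_2),\qquad\phi(\gamma_1)=\phi(\gamma'')+n,$$
for one of the triples and an element $\gamma''$ of a group $\Gamma''$ on our list.

Let $\widehat\Gamma\subset\PSL_2(\CC)\times\ZZ$ be the graph of $\phi$, and similarly for the other groups. We have covered $\widehat\Gamma$ by its cusp group and finitely many cosets of the groups $U(p_1)\widehat\Gamma''U(-p_1)$. If a group is covered by finitely many cosets of subgroups, then one of the subgroups has finite index \cite{Ne}. The cusp group has infinite index. So, after conjugating $\Gamma'$ in $\operatorname{Isom}(\mathbb H^3)$ and possibly changing the sign of its $\phi$, the group $\widehat\Gamma\cap\widehat\Gamma'$ has finite index in $\widehat\Gamma$. It is a lattice, so it also has finite index in $\widehat\Gamma'$.

\smallskip\noindent\textit{Step 4.}
Let $G$ be the group of all $g\in\PSL_2(\CC)$ such that $g\widehat\Gamma g^{-1}$ is commensurable with $\widehat\Gamma$. It contains $\Gamma$ and $\Gamma'$. If $g\in G$ then $g\infty$ is a parabolic point of $\Gamma$. There is only one cusp, so $g=\gamma g_0$ with $\gamma\in\Gamma$ and $g_0\infty=\infty$.

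Conjugation by $g_0$ multiplies translations by a complex number. By \eqref{E:norm} it preserves the real part on a sublattice of finite index. So this number is $1$, and $g_0$ is a translation.

It follows that $g\mu g^{-1}=\gamma\mu\gamma^{-1}$. The conjugates of $\mu$ generate $\Gamma$, so $\Gamma$ is normal in $G$. The quotient is generated by translations, so it is abelian. The same holds for $\Gamma'$. Thus $\Gamma\cap\Gamma'$ contains the commutator subgroups of both groups, and it has finite index in both. It defines the required cover.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:complete}]
The inequality is part of Proposition \ref{P:hol}. If equality holds, then Lemma \ref{L:spectrum} and Proposition \ref{P:rigid} give a common finite cyclic cover of the two complements. Boileau, Boyer, Cebanu and Walsh \cite[Theorem 1.7]{BBCW} proved that distinct hyperbolic knots with a common finite cyclic cover have different volumes. So the complements are homeomorphic, and by \cite{GoL} the knots agree up to mirror image and reversal.

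If $K'$ is also accessible, then exchanging the two knots shows that the volumes are equal. Finally, the finite type invariants of a knot determine all the $M^c_m$.
\end{proof}

\end{document}
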